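\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\ddc}{dd^c}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}

\title[The Yau--Yang conjecture and uniformisation]{The Yau--Yang conjecture and uniformisation under nonnegative bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Cohn-Vossen type inequalities conjectured by Yau and Yang, in every degree and dimension, for complete K\"ahler manifolds with nonnegative bisectional curvature. No condition is imposed at infinity. The main idea is to dominate the rescaled K\"ahler form on a large ball by the amount it shrinks under the K\"ahler--Ricci flow, and to show that this amount, divided by the time, has bounded Monge--Amp\`ere mass. The same flow reduces uniformisation under nonnegative curvature to the positive case, which is the subject of a recent preprint of OpenAI. It follows from that preprint that the universal cover is biholomorphic to the product of $\CC^m$ and a compact Hermitian symmetric space.
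\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\om)$ be a connected complete K\"ahler manifold of dimension $n$ whose holomorphic bisectional curvature is nonnegative, $BK\ge0$. Compact examples were classified by Mok \cite{Mok}. For noncompact $X$, Yau conjectured that $BK>0$ forces $X\cong\CC^n$. Liu \cite{L1} proved this under maximal volume growth; see also \cite{LT}. Datar, Pingali and Seshadri proved it for surfaces of positive sectional curvature, first assuming bounded curvature \cite{DPS1} and then without that assumption \cite{DPS2}. Theorem 1.1 of a recent preprint of OpenAI \cite{O} states that every complete noncompact K\"ahler manifold with $BK>0$ is biholomorphic to $\CC^n$.

The argument of \cite{DPS1} passes through a second conjecture, due to Yau \cite{Yau} and Yang \cite{Yang}. It predicts that if $BK\ge0$, then the scale invariant integrals of $\Ric^k\wedge\om^{n-k}$ over balls with a fixed centre are bounded. For nonnegative sectional curvature, the case $k=1$ follows from Petrunin's estimate \cite{Pet}. The main theorem of \cite{DPS1} is the case $k=n=2$ for positive sectional curvature. The case $k=n$ was later proved for positive sectional curvature in \cite{DPS3} and for $BK>0$ in \cite{DPS4}. For results under noncollapsing assumptions see \cite{L3,JL}. We prove the whole conjecture.

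\begin{thm}\label{thm:YY}
Let $(X^n,\om)$ be a complete K\"ahler manifold with $BK\ge0$, and let $o\in X$. There is a constant $C=C(X,\om,o)$ such that for all $R>0$ and $1\le k\le n$,
$$R^{2k-2n}\int_{B(o,R)}\Ric^k\wedge\om^{n-k}\le C.$$
In particular, $\int_X\Ric^n<\infty$.
\end{thm}

The product of $k$ cigars with $\CC^{n-k}$ shows that the power of $R$ is optimal. By an example of Liu and Zhu \cite{LZ}, the hypothesis cannot be replaced by $\Ric>0$.

Combining our results with \cite[Theorem 1.1]{O}, we also remove strict positivity from uniformisation.

\begin{thm}\label{thm:unif}
Let $(X^n,\om)$ be a complete K\"ahler manifold with $BK\ge0$. Its universal cover is biholomorphic to $\CC^m\times M$, where $M$ is a compact Hermitian symmetric space. If $\Ric>0$ at one point, then $X$ is simply connected. If $X$ is noncompact and $BK>0$ at one point, then $X\cong\CC^n$.
\end{thm}

The technical input for both theorems is the following.

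\begin{thm}\label{thm:flow}
Let $(X^n,\om)$ be complete, noncompact, simply connected, irreducible and nonflat, with $BK\ge0$. There is a K\"ahler--Ricci flow $\om_t\le\om$, $0\le t<\infty$, with $\om_0=\om$, such that:
\begin{enumerate}
\item the function $(\xi,w)\mapsto|\xi|^2_{\om_{|w|^2}}$ is plurisubharmonic (psh) on $T^*X\times\CC$;
\item $\displaystyle\sup_{t>0}\int_X\Big(\Ric(\om)+\frac{\om-\om_t}{t}\Big)^n<\infty$;
\item every $\om_t$ is complete, and $\om_t$ has $BK>0$ for small $t>0$.
\end{enumerate}
\end{thm}

Part (1) is a form of Cao's matrix Harnack inequality \cite{Cao}. We use it to show that $\om-\om_{2R^2}\ge c\,\om$ on $B(o,R)$ for large $R$, with $c>0$ independent of $R$. Theorem \ref{thm:YY} then follows from (2). These two estimates are the main new points. The proof of (2) uses canonical sections as in \cite{CZ,DPS1}, but with extremal psh weights in place of solutions of a Monge--Amp\`ere equation.

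When $BK>0$, the flow, property (1) and completeness are due to \cite{O}. Sections \ref{sec:flow} and \ref{sec:psh} follow the plan described there, and we claim no novelty for that plan. It consists of Hermitian approximations, a scalar comparison with a weight adapted to $\om-\om_t$, penalised discs in $T^*X$, the symplectic bivector, and an optimal ellipsoid in each fibre. Since we need the results for $BK\ge0$, we give full proofs. Thus Theorems \ref{thm:YY} and \ref{thm:flow} do not depend on \cite{O}, while Theorem \ref{thm:unif} does.

\section{Construction of the flow}\label{sec:flow}

In Sections \ref{sec:flow}--\ref{sec:mass}, $X$ is as in Theorem \ref{thm:flow}. We write $\ddc=\sqrt{-1}\p\bar\p$, $\Ric=\Ric(\om)$, $\Delta=\tr_\om\ddc$, $H_t=e^{t\Delta}$ and $r=d(o,\cdot)$.

\subsection{Preliminaries}
We use the standard consequences of $\Ric\ge0$: volume doubling, the mean value and Harnack inequalities \cite{LS,LY}, and $|H_tr-r|\le C\sqrt t$. We also need three results of Ni and Tam \cite[Theorems 0.1, 0.2, 0.4]{NT}.
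\begin{itemize}
\item If $w$ is continuous, psh and of at most linear growth, then $H_tw$ is psh.
\item A continuous psh function that is bounded above is constant.
\item $X$ carries a smooth strictly psh function $\psi$ with bounded gradient.
\end{itemize}

The bundles $K_X^{-1}$ and $TX\otimes K_X^{-1}$ are Nakano semipositive, the latter by the Demailly--Skoda theorem. So the $L^2$ estimates on complete K\"ahler manifolds \cite[Chapter VIII]{Dem}, with weight a multiple of $\psi$ plus logarithmic poles, give holomorphic $n$-forms, functions and vector fields with prescribed jets on any finite set.

If $0\neq s\in H^0(X,K_X)$, then $u=\log|s|^2$ satisfies $\ddc u\ge\Ric$. Suppose $\phi$ is smooth and psh, and $\ddc\phi\ge c\,\om$ on a coordinate ball $B_0$ about $x$. The $L^2$ estimate and the mean value inequality give such a $u$ with
\begin{equation}\label{eq:section}
u(x)=0,\qquad \sup_{B(o,\rho)}u\le C+C\Big(\sup_{B(o,2\rho)}\phi-\inf_{B_0}\phi\Big)^+\quad(\rho\ge1),
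\end{equation}
where $C$ depends on $\phi$ only through $c$. For $\phi=\psi$ this gives $u\le C(1+r)$. Take countably many such sections $s_j$ without common zeros, and rapidly decreasing $\ep_j>0$. As in \cite{O}, the function $\Xi=\log\sum\ep_j|s_j|^2$ is smooth and satisfies
$$\ddc\Xi\ge\Ric,\qquad \Xi\le1+r^{3/2}.$$

\begin{lem}\label{lem:eta}
For every $a>0$ there is a smooth function $\eta_a$ with $r\le\eta_a\le r+a$, $|\nabla\eta_a|\le C_n$ and $|\ddc\eta_a|\le C_n/a$.
\end{lem}

\begin{proof}
By scaling, it suffices to find $\eta$ such that $\eta-r$, $\nabla\eta$ and $\ddc\eta$ have dimensional bounds. Hessian comparison \cite{LW} and Richberg smoothing give a smooth $v$ with $|v-r|\le2$ and $\ddc v\le C\om$. Put $\eta=\int_0^\infty e^{-t}H_tv\,dt$. Then $\Delta\eta=\eta-v$, and $\eta-r$, $\nabla\eta$, $\Delta\eta$ are bounded. If $\lambda_1\ge\dots\ge\lambda_n$ are the eigenvalues of $\ddc\eta$, then in the barrier sense
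$$\Delta\lambda_1\ge(\Delta\eta)_{1\bar1}+\sum_iR_{1\bar1i\bar i}(\lambda_1-\lambda_i)\ge\lambda_1-C.$$
So $y=(\lambda_1-C)^+$ satisfies $\Delta y\ge y$ weakly, and hence $\int_{B(o,\rho)}y^2\le C\rho^{-2}\int_{B(o,2\rho)}y^2$. By Bochner's formula $\int_{B(o,\rho)}|\nabla^2\eta|^2$ grows polynomially, so iteration gives $y=0$. The bound on $\Delta\eta$ then bounds $\lambda_n$ from below.
\end{proof}

For large $L$, choose a regular value $L'\in[4L,5L]$ of $\eta_L$, and let $\Om_L$ be the component of $\{\eta_L<L'\}$ containing $o$. Then $B(o,3L)\subset\Om_L\subset B(o,5L)$.

\subsection{Existence}
We write $\Delta_t$, $\tr_t$, $\Ric_t$ and $S_t$ for the Laplacian, trace, Ricci form and scalar curvature of $\om_t$.

\begin{prop}\label{prop:exist}
There is a smooth K\"ahler--Ricci flow $\om_t=\om-t\Ric+\ddc U$ on $X\times[0,\infty)$ with $U(\cdot,0)=0$ and
$$\om_t\le\om,\qquad F:=-\p_tU=\log\frac{\om^n}{\om_t^n}\ge0,\qquad S_t=\p_tF\ge0.$$
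If $u=\log|s|^2$ with $s\in H^0(X,K_X)$, and $v\ge u$ is smooth with $4t\,\ddc v\le\om$, then
\begin{equation}\label{eq:lower}
U(\cdot,t)\ge t(u-v-C_n).
\end{equation}
\end{prop}

\begin{proof}
On $\Om_L$ let $f=f_0(\eta_L/L')$, where $f_0\ge0$ vanishes on $[0,3/4]$ and equals $-2\log(1-x)$ near $1$. Put $a=e^f$ and $\alpha=a\om$. This is a complete Hermitian metric with bounded geometry of infinite order. It equals $\om$ on $B(o,2L)$, and $|\p f|_\om^2+|\ddc f|_\om\le CaL^{-2}$. Its Chern--Ricci form is $\Ric(\alpha)=\Ric-n\ddc f$. Hence
$$\alpha-T\Ric(\alpha)+T\ddc\Xi\ge\tfrac34\alpha\qquad(T\le cL^2),$$
and all $\alpha$-derivatives of $\Xi$ are bounded. Under these conditions, the existence criterion of Lee and Tam \cite{LT} gives a Chern--Ricci flow
$$h=\alpha-t\Ric(\alpha)+\ddc U,\qquad \p_tU=\log(h^n/\alpha^n),\qquad U(\cdot,0)=0$$
for $t<cL^2$. On compact time intervals it is uniformly equivalent to $\alpha$, with bounded derivatives, so the maximum principle applies. Fix $T$, let $L$ be large, and write $\square=\p_t-\Delta_h$.

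Since $\square\p_t^2U=-|\p_th|^2\le0$, we have $\p_t^2U\le CL^{-2}$. Next, if $\ddc u\ge\Ric$ and $4T\ddc v\le\om$, then for $t\le T$
\begin{equation}\label{eq:super}
\square\big(U+T(v-u)\big)\ge\log\frac{h^n}{\alpha^n}-n+\tfrac12\tr_h\alpha\ge\tfrac14\tr_h\alpha-C_n.
\end{equation}
If also $v\ge u$, this gives $U\ge T(u-v)-C_nt$. We may take $u$ of at most linear growth and finite at any given point, and $v=C(1+\eta_\rho)$ with $\rho$ large. Thus $U$ is locally bounded, uniformly in $L$. By the upper bound on $\p_t^2U$, so is $\p_tU$.

Let $e^y$ be the largest eigenvalue of $h$ relative to $\alpha$. At a point where $y>0$, take $\om$-normal coordinates in which $h$ is diagonal with largest entry $\lambda=h_{1\bar1}$. Replace $y$ by its lower barrier $\log(h_{1\bar1}/g_{1\bar1})-f$. Since $h-a\om$ is closed,
\begin{align*}
\square y={}&\sum_ih^{i\bar i}\Big(\frac{a_{1\bar1}-a_{i\bar i}}{\lambda}+f_{i\bar i}-R_{i\bar i1\bar1}\Big)\\
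&+\sum_ih^{i\bar i}\Big(\frac{|\p_ih_{1\bar1}|^2}{\lambda^2}-\sum_j\frac{h^{j\bar j}|\p_1h_{i\bar j}|^2}{\lambda}\Big),
\end{align*}
and $|\p_ih_{1\bar1}-\p_1h_{i\bar1}|\le|a_i|$. Keeping only $j=1$, we get
$$\square y\le CL^{-2}\tr_h\alpha+e^{-2y}|\p y|_h^2.$$
Therefore $\tilde y=y^+-1+e^{-y^+}$ satisfies $\square\tilde y\le CL^{-2}\tr_h\alpha$. By \eqref{eq:super} with $u=\Xi$ and $v=0$, the function $\tilde y-4CL^{-2}(U-T\Xi+C_nt)$ is a subsolution. Hence $\tilde y\le C_TL^{-2}(L^{3/2}+|\Xi|)$, which tends to $0$ locally uniformly.

On compact sets the flows $h$ are thus K\"ahler and uniformly equivalent to $\om$. By interior estimates \cite{SW}, a subsequence converges smoothly on $X\times[0,\infty)$ as $L\to\infty$. The limit has all the stated properties.
\end{proof}

\subsection{Two barriers}
Fix $T>0$. The next lemma says that data placed near $\p\Om_L$ have little influence near $o$.

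\begin{lem}\label{lem:L1}
Let $h,D$ be smooth functions on $\overline{B(o,2L)}\times[0,T]$ with
$$D(\cdot,0)=0,\qquad 0\le h\le\min(D,1+F),\qquad \p_t(D\om_t^n)\le(\Delta_th)\om_t^n.$$
For each compact $K$ and all $L\ge L_0(K,T)$, we have $\int_KD\om_t^n\le\exp(-\frac12L^{1/8})$.
\end{lem}

\begin{proof}
Fix $u=\log|s|^2\le C(1+r)$ with $u(o)=0$. The function $\max_{\overline{B(x,\rho)}}u$ is convex in $\log\rho$. This is Liu's three circle theorem \cite{L2}, whose proof uses only that $u$ is psh. Hence
$$\max_{\overline{B(x,4\rho)}}u-\max_{\overline{B(x,\rho)}}u\le CL\qquad\text{if }r(x),\rho\le20L.$$
By the weak Harnack inequality, the mean oscillation of $u$ on these balls is at most $CL$. The John--Nirenberg inequality gives
\begin{equation}\label{eq:JN}
\int_{B(o,2L)}e^{c|u|/L}\om^n\le CL^{2n}.
\end{equation}
By \eqref{eq:lower} and $F(\cdot,t)\le-U(\cdot,t+1)$, on $B(o,2L)\times[0,T]$ we have
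$$F\le C(L+|u|),\qquad \Psi:=Tu-U\le C_1L.$$
Also $\p_t\Psi\ge0$ and $\ddc\Psi\ge\om-\om_t$.

Put $\eta=\eta_{L/4}$ and $\phi(x)=2-((1-x)^+)^4$. Let $\varrho_0$ be a cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$\zeta=e^{-L^{-7/8}\eta}\varrho_0(\eta/L)^2,\qquad \chi=\phi\big(L^{-3/2}(C_1L-\Psi)\big)\,\zeta.$$
Then $\chi$ is $C^2$ and $\p_t\chi\le0$. Since $\phi'^2\le-2\phi''$, the Cauchy--Schwarz inequality gives
$$(\p_t+\Delta_t)\chi\le-L^{-3/2}\phi'\zeta(\tr_t\om-n)+2|\Delta_t\zeta|+2|\p\zeta|_t^2/\zeta.$$
Where $\eta\le L$, the last two terms are at most $CL^{-7/4}\zeta\tr_t\om$. Where $u\ge-cL^{3/2}$, we have $\phi'\ge\frac12$. So for large $L$,
$$(\p_t+\Delta_t)\chi\le\chi+C\big(e^{-L^{1/8}}+\mathbf 1_{\{u<-cL^{3/2}\}}\big)\tr_t\om.$$
Using $(\tr_t\om)\om_t^n\le n\om^n$ and \eqref{eq:JN}, we obtain
$$\frac d{dt}\int\chi D\om_t^n\le\int h\,(\p_t+\Delta_t)\chi\,\om_t^n\le\int\chi D\om_t^n+L^Ce^{-L^{1/8}}.$$
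Since $\chi\ge e^{-L^{1/8}/3}$ on $K$, Gronwall's inequality finishes the proof.
\end{proof}

\begin{lem}\label{lem:barriers}
For large $L$ there are smooth functions $F_L$ on $\overline{\Om_L}\times[0,T]$ and $B_L\ge0$ on $X\times[0,T]$ such that:
\begin{enumerate}
\item $F_L=0$ on the parabolic boundary, $\p_tF_L\le e^{F_L-F}\tr_t(\Ric+\ddc F_L)$, and $F_L\to F$ in $L^1_{\rm loc}$;
\item $(\p_t-\Delta_t)B_L\ge0$, $B_L=1+F$ outside $\Om_L$, and $LB_L\to0$ locally uniformly.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $(\p_t-\Delta_t)F=\tr_t\Ric\ge0$. Take $\varrho\in C_c^\infty(\Om_L)$ with $0\le\varrho\le1$ and $\varrho=1$ on $B(o,2L)$.

(1) Solve $\p_tF_L=e^{F_L-F}(\Delta_tF_L+\varrho\tr_t\Ric)$ with zero data. Comparison gives $0\le F_L\le F$. The equation is therefore uniformly parabolic and has a smooth solution. Lemma \ref{lem:L1} applies to $h=F-F_L$ and $D=e^h-1$.

(2) Solve $(\p_t-\Delta_t)e=\varrho\tr_t\Ric$ on $\Om_L$, with initial value $\varrho$ and zero lateral values. Then $h=1+F-e$ is a supersolution, $0\le h\le1+F$, and on $B(o,2L)$ it solves the heat equation with zero initial value. Since $S_t\ge0$, Lemma \ref{lem:L1} applies with $D=h$. Local parabolic estimates then give $Lh\to0$ locally uniformly. Choose a smooth concave nondecreasing $\phi$ with $0\le\phi(x)\le2x$ and $\phi=1$ near $1$. Put $B_L=(1+F)\phi(h/(1+F))$, extended by $1+F$. This is a concave nondecreasing function of two supersolutions, hence a supersolution.
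\end{proof}

\section{Plurisubharmonicity of the cotangent norm}\label{sec:psh}

We prove Theorem \ref{thm:flow}(1) in this section. A \emph{disc} is a continuous map on $\overline\DD$ that is holomorphic in $\DD$ and has $W^{1,2}$ boundary values. The discs in $\CC$ form a Banach algebra $\cA$ with maximal ideal space $\overline\DD$. We write $\av$ for the mean over $\p\DD$.

\subsection{Discs of bounded area}
The following lemma substitutes for Steinness, which is not available at this stage.

\begin{lem}\label{lem:area}
Let $K\subset X$ be compact and let $A>0$. All discs in $X$ with boundary in $K$ and area at most $A$ lie in one compact set.
\end{lem}

\begin{proof}
Otherwise, after reparametrising, there are such discs $z_j$ with $z_j(0)\to\infty$. The functions $r\circ z_j$ have bounded Dirichlet integrals and bounded boundary values, so they are bounded in $L^2$. The subharmonic functions $\Xi\circ z_j\le\max_K\Xi$ are therefore bounded in $L^1_{\rm loc}$. It follows that the measures $z_j^*\Ric$ have locally bounded mass, and we may assume that they converge.

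The Gauss equation gives $\ddc\log|z_j'|^2\ge-z_j^*\Ric$. On a subdisc where these measures have small mass, let $p_j\le0$ be their Green potentials. Then $|z_j'|^2e^{p_j}$ is subharmonic with bounded integral, and $e^{-p_j}$ is bounded in $L^2$ by \cite{BM}. So $|z_j'|$ is bounded in $L^4_{\rm loc}$ there, and the $z_j$ are equicontinuous. A subsequence thus converges on a punctured neighbourhood of $0$ to a holomorphic map $z$ with $\int z^*(\om+\Ric)<\infty$.

We claim that the images under $z$ of small circles about $0$ converge to a point $x\in X$. Granting this, choose a holomorphic map $P:X\to\CC^N$ with $P(x)=0$ and $|P|\ge1$ on $\p B(x,1)$. For large $j$, the map $z_j$ sends a fixed small circle into $B(x,1)\cap\{|P|<1\}$. By the maximum principle, the image of the enclosed disc misses $\p B(x,1)$. So $z_j(0)\in B(x,1)$, a contradiction.

To prove the claim, use the coordinate $s+i\theta=-\log\zeta$, and let $\sigma$ be the derivative of $z$ in it. Trivialise $z^*TX$ by parallel transport in $s$. Then $\p_s\sigma=-A(s)\sigma$, where $A(s)=i\nabla_\theta$ is self-adjoint on $L^2(S^1,\CC^n)$, and $\int\|\sigma\|^2ds<\infty$. The derivative $A'$ is multiplication by the curvature. Hence $A'\ge0$, and $k(s)=\int\tr A'\,d\theta$ is integrable.

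The spectrum of $A$ consists of $n$ cosets of $\mathbb Z$, and its eigenfunctions have constant length. So the eigenvalues are nondecreasing, have speed at most $k$, and converge. Because they converge from below, there is $\mu>0$ such that none lies in $(0,\mu)$ for large $s$. Let $\Pi(s)$ be the projection onto the positive part of the spectrum. In an eigenbasis, $\Pi'$ has entries only between eigenvalues $\lambda\ge\mu$ and $\lambda'\le0$, and these are at most $k/(\lambda-\lambda')$ in modulus. Hilbert's inequality gives $\|\Pi'\|\le Ck$. Thus $a=\|(1-\Pi)\sigma\|$ and $b=\|\Pi\sigma\|$ satisfy
$$a'\ge-Ckb,\qquad b'\le-\mu b+Cka.$$
In particular $(\arctan(b/a))'\le Ck$. If $a>b$ at some large $s$, then $b\le2a$ from then on. In that case $a$ stays bounded away from $0$, contradicting $a\in L^2$. So $a\le b$ eventually, and $\|\sigma\|$ decays exponentially. The lengths of the circles therefore tend to $0$, and some ray has finite length. The claim follows from completeness.
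\end{proof}

\subsection{A variational problem}
Let $N=T^*X$ and $q(\xi,t)=|\xi|^2_{\om_t}$. Then $q\ge q(\cdot,0)$, and $q(\cdot,0)$ is psh because $BK\ge0$. Along a disc $\gamma=(\xi,w)$ in $N\times\CC$ we always put $t=|w|^2$.

Fix $T_1$ and a large $L_1$. Let $\Om=\Om_{L_1}$, and let $\bar F=F_{L_1}$ be given by Lemma \ref{lem:barriers} on $[0,T_1]$. A \emph{configuration} is a finite family of discs $\gamma_i=(\xi_i,w_i)$ with the following properties: the $w_i(0)$ coincide; the $\xi_i(0)$ lie in and span one fibre $T_z^*X$; and $(z,t_0)\in\overline\Om\times[0,T_1]$, where $t_0=|w_i(0)|^2$. In an $\om$-unitary frame, set
$$\Sigma=\sum_i\xi_i(0)\xi_i(0)^*,\qquad Q=\Sigma^{-1},\qquad c_i=Q(\xi_i(0)).$$
Here $Q$ is viewed as a Hermitian form on $T_z^*X$. For $\ell\ge0$ and $A=1+\max|\p_t\bar F|$, define
$$b_\ell=\bar F-\log(1+\ell e^{At}),\qquad I_\ell=\sum_i\av q(\gamma_i)-n-\log\det\Sigma-b_\ell(z,t_0).$$
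The submean inequality for $q(\cdot,0)$ gives
\begin{equation}\label{eq:coercive}
I_\ell\ge\tr\Sigma-n-\log\det\Sigma-b_\ell\ge-b_\ell.
\end{equation}

\begin{prop}\label{prop:I}
$I_0\ge0$ for every configuration.
\end{prop}

This implies Theorem \ref{thm:flow}(1). Indeed, take $n$ discs whose centres form an $\om_{t_0}$-unitary basis, with all but the first constant. We get $\av q(\gamma_1)\ge1-(F-F_{L_1})(z,t_0)$. Letting $L_1\to\infty$ along a subsequence, we see that $q$ has the submean property at all centres over almost every $(z,t_0)$. Its Levi form is therefore nonnegative.

Suppose that Proposition \ref{prop:I} fails. The infimum of $I_\ell$ is continuous in $\ell$ and tends to $\infty$, so it vanishes for some $\ell>0$. Fix this $\ell$, and write $I=I_\ell$, $b=b_\ell$ and $\beta=\Ric+\ddc b$. By Lemma \ref{lem:barriers}(1),
\begin{equation}\label{eq:strict}
e^{b-F}\tr_t\beta-\p_tb\ge(A-\p_t\bar F)\frac{\ell e^{At}}{1+\ell e^{At}}\ge\frac{\ell}{1+\ell}.
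\end{equation}
We will contradict this inequality by varying an almost minimising configuration.

Let $\ka>0$ be small, and choose a configuration $\Gamma$ with $I\le\ka^3$. Replacing each $(\xi_i,w_i)$ by $j$ copies of $(\xi_i/\sqrt j,w_i)$ preserves $I$, so we may assume that $\sum c_i^2\le\ka^2$. Let $k$ be the number of discs in $\Gamma$. Choose $T>T_1$ larger than all values of $t$ on these discs.

Let $W_0\ge0$ be smooth on $[0,7)$, zero on $[0,6]$, and equal to $(7-x)^{-2}$ near $7$. For large $L$ put $Y=\{\eta_L<7L\}$ and $W=W_0(\eta_L/L)$, and let
$$G=q+LB_L+W+L^{-1}(T-t)^{-2}\qquad\text{on }O=T^*Y\times[0,T).$$
The function $\varpi=1+G$ is proper on $O$. We take $L$ so large that $\sum\av(G-q)\le\ka^3$ on $\Gamma$. A disc is \emph{admissible} if its boundary curve $(\xi,t)$ lies in $O$.

Choose finitely many holomorphic functions that embed a neighbourhood of $\overline Y$, and finitely many holomorphic vector fields that span over $\overline Y$. Viewed as functions on $N$, they form a map $\Phi$ that embeds $N|_{\overline Y}$ in a Euclidean space. Let $\pi=\sum\p_{z_j}\wedge\p_{\xi_j}$ be the canonical holomorphic bivector on $N$. The Hamiltonian fields $Z_j$ of the components of $\Phi$ span $TN$ over $\overline Y$.

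Call a locally Lipschitz tensor on $O$ \emph{tame} if, in a finite atlas over $\overline Y$, it and its first derivatives are $O(\varpi^p)$ for some $p$. The derivatives of $G$, the fields $Z_j$, the metric $e=|d\Phi|^2$ and its inverse are tame. Define
$$E(\gamma)=\av\Big(\varpi^{p_0}\big(|(\Phi\circ\xi)'|^2+|t'|^2\big)+|w'|^2\Big)+\operatorname{Area}(\text{projection of $\xi$ to }X).$$
Primes now denote derivatives along the circle, and $p_0$ is so large that $\av|(\log\varpi)'|^2\le CE$. On configurations of $k$ admissible discs we minimise
$$J_\ep=I+\ka\sum c_i^2+\sum\av(G-q)(\gamma_i)+\ep\sum E(\gamma_i).$$

A minimiser exists for each $\ep>0$. Along a minimising sequence the boundary curves are bounded in $W^{1,2}$. By Lemma \ref{lem:area} and the maximum principle, the discs stay in a compact set and subconverge uniformly. By \eqref{eq:coercive}, $\Sigma$ stays nondegenerate. The limiting boundary curves are $C^{1/2}$ and have $\av G<\infty$, so the inverse square poles of $G$ keep them inside $O$. Finally, $E$ is lower semicontinuous.

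As $\ep\to0$ the minima decrease to $\inf J_0$. Hence the minimisers satisfy
\begin{equation}\label{eq:epsE}
\ep E(\gamma_i)\to0.
\end{equation}
Their boundary distributions are tight. Along a sequence $\ep\to0$, they converge to probability measures $\mu_i$ on $O$, and $(z,t_0)$ converges.

For small $\ep$ we have $J_\ep\le4\ka^3$. Therefore $I\le4\ka^3$, $c_i\le2\ka$ and $\int(G-q)\,d\mu_i\le1$. Since $b\le-\log(1+\ell)$ on the parabolic boundary, \eqref{eq:coercive} confines $(z,t_0)$ to a compact subset of $\Om\times(0,T_1]$ that is independent of $\ka$.

We now use that $I\ge0$ on all configurations. Scaling the $\xi_i$ by a common factor shows that $\sum\av q(\gamma_i)=n+O(\ka)$, and so $\log\det Q=b+O(\ka)$. Adjoining a constant disc with $q(\xi,t_0)=\ka$ shows that $\log(1+Q(\xi))\le\ka+4\ka^3$, and so $Q\le(1+C_n\ka)q$. Since $\det q=e^F$, these two facts give
\begin{equation}\label{eq:Q}
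Q\ge(1-C_n\ka)e^{b-F}q\qquad\text{at }(z,t_0).
\end{equation}

\subsection{Variations of the discs}
We first vary the time coordinate.

\begin{lem}\label{lem:time}
The function $t\,\p_tG$ equals a constant $p_i$ on the support of $\mu_i$, and $\sum p_i\le t_0\,\p_tb(z,t_0)$.
\end{lem}

\begin{proof}
Take real $\phi_i\in C_c^\infty(O)$ with $\int\phi_i\,d\mu_i=1$. Let $a_i\in\cA$ have $a_i(0)=1$ and boundary real part $\phi_i(\gamma_i)/\av\phi_i(\gamma_i)$. Then $\av|a_i'|^2\le CE(\gamma_i)$. Replace $w_i$ by $w_ie^{sa_i}$ for small $s\le0$. The boundary values of $t$ change only on the support of $\phi_i$, so the derivative of $E$ is $O(1+E)$. Minimality and \eqref{eq:epsE} give $\sum\int\phi_i\,t\,\p_tG\,d\mu_i\le t_0\p_tb$. Since the $\phi_i$ may change sign, the lemma follows.
\end{proof}

Next we construct variations of $\xi$ that have a controlled effect on $E$.

\begin{lem}\label{lem:frame}
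Let $\La$ be a Hermitian metric on $TN$ over $O$, with $\La$ and $\La^{-1}$ tame, and let $\gamma=(\xi,w)$ be admissible. Then $\xi^*TN$ has a continuous frame $V_1,\dots,V_{2n}$ that is holomorphic in $\DD$ and $\La$-unitary on $\p\DD$.

Let $p$ be large, depending only on the growth exponents, and let $\nu\ge1$. Let $\vartheta$ be the outer function with $|\vartheta|=\min(1,\nu/\varpi)^p$ on $\p\DD$ and $\vartheta(0)>0$. For $a\in\CC^{2n}$, let $V$ be either $\vartheta^3\sum a_lV_l$ or $\zeta\vartheta^3\sum a_lV_l$. Then $V$ is tangent to a holomorphic family of discs $\xi_s$ whose centres follow any prescribed holomorphic germ tangent to $V(0)$, and
$$\p_s\p_{\bar s}E(\xi_s,w)\big|_{s=0}\le C|a|^2(1+E(\gamma)).$$
The constant $C$ does not depend on $\gamma$.
\end{lem}

\begin{proof}
Enlarge $\Phi$ and $Z$ to systems $\tilde\Phi$ and $\tilde Z$ that embed and span along the whole disc. The matrix $M=d\tilde\Phi(\tilde Z)$ has entries in $\cA$ and rank $2n$ on $\overline\DD$. Its $2n$-minors generate the unit ideal, so Cramer's rule gives a matrix $M^-$ over $\cA$ with $MM^-M=M$. Thus every section of $\xi^*TN$ of class $\cA$ is an $\cA$-linear combination of the $\tilde Z_j$. These sections form the image of the idempotent $MM^-$. Dilation deforms this idempotent to a constant one, so its image is free.

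On $\p\DD$, the Gram matrix of a basis is positive definite and lies in the Wiener algebra. It therefore factors as $P^*P$, with $P^{\pm1}$ holomorphic in $\DD$ and continuous on $\overline\DD$ \cite{GK}. This gives the frame. Let $V^l$ be the dual frame.

Let $\alpha$ be a component of $d\Phi$. Write its $\La$-dual vector as $\sum r_jZ_j$, with $r_j$ tame. On $\p\DD$,
$$\overline{\vartheta^2\alpha(V_l)}=\sum_j\big[\vartheta V^l(Z_j)\big]\big[\bar\vartheta^2\vartheta^{-1}r_j\big].$$
Each first factor $g_1$ is holomorphic and bounded by $C$. Each second factor $g_2$ satisfies $\av|g_2'|^2\le CE$, because $\av|(\log\vartheta)'|^2\le CE$. If $P_m$ denotes projection onto the frequencies $\le-m$, then $\|P_m(g_1g_2)\|_2\le\|g_1\|_\infty\|P_mg_2\|_2$. Square this and sum over $m\ge1$ with weights $2m-1$. The left side of the display is antiholomorphic, so we obtain $\av|(\vartheta^2\alpha(V_l))'|^2\le CE$. The remaining factor of $\vartheta$ absorbs any fixed power $\varpi^{p_1}$, and hence
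\begin{equation}\label{eq:V}
\sup_{\p\DD}\varpi^{p_1}|d\Phi(V)|^2\le C|a|^2,\qquad \av\varpi^{p_1}|(d\Phi(V))'|^2\le C|a|^2(1+E).
\end{equation}

In particular $V=\sum v_j\tilde Z_j$ with $v_j\in\cA$. Let $\xi_s(\zeta)$ be the image of $\xi(\zeta)$ under the time one flow of $\sum(sv_j(\zeta)+e_j(s))\tilde Z_j$. The implicit function theorem provides holomorphic $e_j(s)=O(s^2)$ that give the prescribed centres. The family is holomorphic in $s$, so $\p_s\p_{\bar s}E$ at $s=0$ involves only $V$. Since $\om$ is closed, the area term contributes $\int_\DD\ddc|V_X|^2_\om$, where $V_X$ is the projection of $V$ to $TX$. By Stokes' theorem, this is a boundary integral that is linear in the first derivatives of $V_X$ and of the projected disc. All terms are now bounded by \eqref{eq:V}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:I}]
Let $\cL$ be the Levi form of $G$ on $N$ at fixed $t$. Write $\cL=\cL^+-\cL^-$ for its decomposition relative to $e$. By Lemma \ref{lem:frame} and \eqref{eq:epsE}, the penalty $\ep E$ contributes at most $o(1)|a|^2$ to each second variation below.

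First take $\La=e+j\cL^+$ with $j>0$. Vary one disc by $\zeta\vartheta^3V_l$, keeping its centre fixed, and sum over $l$. As $\ep\to0$ we get
$$0\le\int\min(1,\nu/\varpi)^{6p}\tr_\La\cL\,d\mu_i.$$
Since $\tr_\La\cL\le2n/j-\tr_e\cL^-$, letting $j\to\infty$ shows that $\cL\ge0$ on the support of $\mu_i$.

Now take $\La=\cL^++\delta e$ with $\delta>0$. Let $\La_i$ be the metric at $\xi_i(0)$ that makes the frame of the $i$-th disc unitary. Since $\av\varpi$ is bounded, $\vartheta(0)\ge e^{-C/\nu}$, and we fix $\nu$ large. In holomorphic coordinates near $z$, consider vectors $(v,\dot\xi_i)$ at the centres with a common base component $v$. For small $\ep$, minimality gives
\begin{equation}\label{eq:second}
(1+\ka)\sum_i\La_i(v,\dot\xi_i)\ge\beta(v)+(1-4\ka)\Theta(\dot\xi_1,\dots,\dot\xi_k).
\end{equation}
Here $\Theta\ge0$ is the Levi form of $\log\det\sum\xi_i\xi_i^*$, that is, the pullback of the Fubini--Study form of the Grassmannian $Gr(n,k)$. We have used that the Levi form of $\sum c_i^2$ is at most $4\Theta$. To see this, note that the $c_i$ are the diagonal entries of the projection $P\in Gr(n,k)$, and that $P_1=\p P$ satisfies $|P_1|^2=\Theta$ and $\p\bar\p P=P_1P_1^*-P_1^*P_1$.

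Let $C_i$ be the restriction of $\La_i$ to the fibre, and let $D_i(v)=\min_{\dot\xi}\La_i(v,\dot\xi)\ge0$. If only $\dot\xi_i$ is nonzero, then $\Theta=(1-c_i)Q(\dot\xi_i)$. So \eqref{eq:second} and \eqref{eq:Q} give
$$C_i\ge(1-C_n\ka)e^{b-F}q,\qquad(1+\ka)\sum D_i\ge\beta.$$
Split $TN$ into the fibre and its $\La_i$-orthogonal complement. The mixed component of $\pi$ has squared norm $C_i^{j\bar l}(D_i)_{j\bar l}$. Therefore
\begin{equation}\label{eq:centre}
\sum_i|\pi|^2_{\La_i}\ge(1-C_n\ka)e^{b-F}\tr_{t_0}\beta.
\end{equation}
The coefficients of $w_i\pi$ in the frame are holomorphic, so
\begin{equation}\label{eq:jensen}
\log\big(t_0|\pi|^2_{\La_i}\big)\le\av\log\big(\ka/k+t|\pi|^2_\La\big)(\gamma_i).
\end{equation}
The integrand is $O(1+\log\varpi)$. Letting $\ep\to0$ and then $\delta\to0$, the right side tends to $\int\log(\ka/k+t|\pi|^2_\cL)\,d\mu_i$.

In $\om_t$-normal coordinates $\cL$ is block diagonal, with the identity as its fibre block. By the flow equation, the trace of the base block of $\ddc q$ is $\p_tq$. So on the support of $\mu_i$,
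$$0\le t|\pi|^2_\cL=t\big(\p_tq+L\Delta_tB_L+\Delta_tW\big)\le p_i+t\Delta_tW.$$
The last term vanishes off $\mathcal W=\{\eta_L\ge6L\}$, and on $\mathcal W$ it is at most $C_nTe^F(1+W)^2$. Since $B_L=1+F$ on $\mathcal W$, we have $\int_{\mathcal W}(1+F)\,d\mu_i\le1/L$. In particular $\mu_i(\mathcal W)<1$, so $p_i\ge0$. Using also $\int W\,d\mu_i\le1$, we get
$$\int\log(\ka/k+t|\pi|^2_\cL)\,d\mu_i\le\log(\ka/k+p_i)+C(n,k,T,\ka)L^{-1/2}.$$
As $L$ was chosen after $\ka$, $k$ and $T$, we may assume that the error is at most $\ka$. Now \eqref{eq:centre}, \eqref{eq:jensen} and Lemma \ref{lem:time} give
$$(1-C_n\ka)\,t_0\,e^{b-F}\tr_{t_0}\beta\le e^\ka(\ka+t_0\p_tb)\qquad\text{at }(z,t_0).$$
The point $(z,t_0)$ lies in a fixed compact subset of $\Om\times(0,T_1]$. For small $\ka$ this contradicts \eqref{eq:strict}.
\end{proof}

\section{Forms with bounded mass}\label{sec:mass}

We now prove Theorem \ref{thm:flow}(2). The idea is to choose, among psh functions of a given growth, a weight with almost the largest possible curvature near $o$. This choice bounds the vanishing orders of holomorphic functions of comparable growth. A dimension count then bounds the mass.

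\subsection{Extremal weights}
In this section all psh functions $w$ have $e^w$ continuous and $w\le C(1+r)$. By truncation, $H_tw$ is smooth, psh and nondecreasing in $t$, and $H_tw\ge w$. Since $\Delta H_1w\ge H_1(\Delta w)$, the Lelong number of $w$ at $o$ satisfies
\begin{equation}\label{eq:lelong}
\nu(w,o)\le C_0\,\Delta H_1w(o),
\end{equation}
with $C_0$ independent of $w$. Define
$$\cP_R=\{w\text{ psh}:\ w\le R+r,\ H_1w(o)\ge0\},\qquad c_R=\sup_{w\in\cP_R}\Delta H_1w(o).$$
A small multiple of $\psi-\psi(o)$ shows that $c_R\ge c>0$.

\begin{lem}\label{lem:const}
Let $R_j\to\infty$, and let $w_j\le R_j+r$ be psh. Suppose that $H_1w_j(x_j)\ge0$ for a bounded sequence $x_j$. Then a subsequence of $H_tw_j/R_j$ converges in $C^\infty_{\rm loc}(X\times(0,\infty))$ to a constant in $[0,1]$, and $w_j/R_j$ converges to the same constant in $L^1_{\rm loc}$. In particular, $R/c_R\to\infty$.
\end{lem}

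\begin{proof}
The functions $H_t(R_j+r-w_j)/R_j$ are nonnegative solutions of the heat equation, bounded at $(x_j,t)$ for each $t\ge1$. The Harnack inequality gives a smooth subsequential limit of $H_tw_j/R_j$. This limit is psh and at most $1$, so it is constant in space, and hence in time. Finally, $H_1w_j-w_j\ge0$ and $H_1(H_1w_j-w_j)(o)=o(R_j)$. This gives the convergence in $L^1_{\rm loc}$.
\end{proof}

\begin{lem}\label{lem:extremal}
There are a constant $A$, a sequence $R\to\infty$ and sections $s_R\in H^0(X,K_X)$ such that $u_R=\log|s_R|^2$ satisfies
$$u_R(o)=0,\qquad u_R\le A(R+r)/c_R.$$
\end{lem}

\begin{proof}
Choose $w_R\in\cP_R$ with $\Delta H_1w_R(o)\ge c_R/2$, and put $\theta_R=c_R^{-1}\ddc H_tw_R\ge0$. For fixed $t\ge1$ and large $R$ we have $\frac12H_{t-1}w_R\in\cP_R$. Hence $\tr\theta_R(o,t)\le2$. By the Harnack inequality the forms $\theta_R$ are locally uniformly bounded on $X\times(0,\infty)$. They solve the Lichnerowicz heat equation, so they subconverge smoothly to a solution $\theta\ge0$ with $\tr\theta(o,1)\ge\frac12$.

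By the strong maximum principle \cite{Ham,NT}, the kernel of $\theta$ is parallel at some time $t_1$ slightly greater than $1$. Since $X$ is irreducible, $\theta(\cdot,t_1)>0$. So $\phi_R=H_{t_1}w_R/c_R$ satisfies $\ddc\phi_R\ge c\,\om$ on a coordinate ball $B_0$ about $o$, with $c$ and $B_0$ independent of $R$. For large $R$ we have $\phi_R\le2(R+r)/c_R$, and Lemma \ref{lem:const} gives $\phi_R\ge-R/c_R$ on $B_0$. Now apply \eqref{eq:section}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flow}(2)}
Fix $t>0$ and a compact set $K$, and write $U=U(\cdot,t)\le0$. Multiply the metric of $K_X^{-2}$ by $e^{U/t}$. The new curvature form is
$$\sigma=2\Ric-\frac{\ddc U}{t}=\Ric+\frac{\om-\om_t}{t}\ge0.$$
Let $\mathcal H_m$ be the Hilbert space of sections $\tau\in H^0(X,K_X\otimes K_X^{-2m})$ with
$$\|\tau\|^2=\int_X|\tau|^2e^{mU/t}\om^n<\infty,$$
and let $\mathcal B_m=\sup_{\|\tau\|\le1}|\tau|^2e^{mU/t}$ be its Bergman function. The peak section construction \cite{Tian} gives
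\begin{equation}\label{eq:bergman}
\liminf_{m\to\infty}m^{-n}\mathcal B_m\,\om^n\ge c_n\sigma^n
\end{equation}
at every point. This construction needs only completeness, $\sigma\ge0$, and positivity of $\sigma$ near the point in question. Where $\sigma$ is degenerate there is nothing to prove.

Take $R$ from Lemma \ref{lem:extremal}, large in terms of $t$ and $K$. The function $v=A(R+\eta_R)/c_R$ dominates $u_R$, and $|\ddc v|\le C/(Rc_R)$. So \eqref{eq:lower} gives $u_R-U/t\le v+C_n$. For $\|\tau\|=1$, the holomorphic function $f=\tau s_R^{2m-1}$ therefore satisfies
$$|f|^2\le|\tau|^2e^{mU/t}\,e^{2m(v+C_n)}.$$
By the mean value inequality on balls about $o$,
$$w:=m^{-1}\log|f|^2\le A_1(R+r)/c_R.$$
The constant $A_1$ is independent of $t$, $K$, $R$ and $m$.

Let $K_R=\{x\in K:u_R(x)\ge-R/c_R\}$. By Lemma \ref{lem:const}, the volume of $K\setminus K_R$ tends to $0$ as $R\to\infty$. Suppose that $|\tau|^2e^{mU/t}\ge e^{-m}$ at some $x\in K_R$. Then $w(x)\ge-3R/c_R$. Hence
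$$\tilde w=\frac{c_Rw+4R}{A_1+4}\quad\text{satisfies}\quad\tilde w\le R+r,\qquad H_1\tilde w(x)\ge\frac R{A_1+4}.$$
Lemma \ref{lem:const} shows that $H_1\tilde w(o)\ge0$ once $R$ is large in terms of $K$, uniformly in $m$ and $\tau$. Thus $\tilde w\in\cP_R$, and $\Delta H_1\tilde w(o)\le c_R$. The factors $c_R$ cancel, and \eqref{eq:lelong} gives $\nu(w,o)\le C_0(A_1+4)$. So $\tau$ vanishes at $o$ to order at most $A_2m$, where the integer $A_2$ is independent of $t$, $K$, $R$ and $m$.

Now consider the subspace of $\mathcal H_m$ of sections vanishing at $o$ to order greater than $A_2m$. We have shown that its Bergman function is at most $e^{-m}$ on $K_R$. Its codimension is at most $\binom{A_2m+n}{n}$. Therefore
$$\int_{K_R}\mathcal B_m\,\om^n\le\binom{A_2m+n}{n}+e^{-m}\int_K\om^n.$$
By \eqref{eq:bergman} and Fatou's lemma, $\int_{K_R}\sigma^n\le C_nA_2^n$. Let $R\to\infty$, and then let $K$ exhaust $X$. \qed

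\section{Proofs of the main theorems}

\subsection{Harnack inequalities}
Let $X$ still be as in Theorem \ref{thm:flow}. By part (1), each $\om_t$ has $BK\ge0$. In $\om_t$-normal coordinates, evaluate the Levi form of $q$ on the vector with components $tv$, $-t\Ric_t\xi$ and $w$ in the variables $z$, $\xi$ and $w$. After division by $t^2$, the result is
$$\p_t\Ric_t+\Ric_t^2+\frac{\Ric_t}t+2\operatorname{Re}\nabla_v\Ric_t+R_t(v,\bar v,\cdot,\cdot)\ge0.$$
Let $\lambda$ be the least eigenvalue of $\Ric_t$ relative to $\om_t$, and let $e$ be a corresponding unit eigenvector. Since $BK\ge0$, we have $R_t(v,\bar v,e,\bar e)\le\lambda|v|_t^2$. So along any path $x(t)$,
$$\frac d{dt}(t\lambda)\ge-|\dot x|_t^2\,t\lambda\qquad\text{almost everywhere}.$$
The metrics decrease in time. Integrating, we find that for $0<t_1<t_2$,
\begin{equation}\label{eq:harnack}
t_2\lambda(y,t_2)\ge t_1\lambda(x,t_1)\exp\Big(-\frac{d_{t_1}(x,y)^2}{t_2-t_1}\Big).
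\end{equation}
Taking the trace instead gives the same inequality for $S_t$.

\subsection{Proof of Theorem \ref{thm:flow}(3)}
Suppose that a divergent curve $c$ has finite $\om_{t_1}$-length. The union of the $\om$-balls $B(x,1)$, $x\in c$, is bounded for $\om_{t_1}$. By \eqref{eq:harnack} for $S_t$, on this union we have $0\le\Ric_t\le(C/t)\om_t$ for $t\le t_1$. Hence $c$ has finite $\om_t$-length for every $t>0$. Under this bound on $\Ric_t$, the shrinking balls lemma \cite[Corollary 3.3]{ST} gives $B_{\om_t}(x,1-C'\sqrt t)\subset B(x,1)$ for all $x\in c$. For small $t$, this places a tail of $c$ in a compact set, a contradiction. So every $\om_t$ is complete.

The metric $\om$ is not Ricci flat, since it is nonflat with $BK\ge0$. It is not symmetric, since it would then be Einstein with positive constant, and hence compact. By Berger's theorem its holonomy group is $U(n)$. The holonomy algebra is spanned by finitely many parallel translates of curvature endomorphisms, so $\om_t$ also has holonomy $U(n)$ for small $t$.

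Along a K\"ahler--Ricci flow with $BK\ge0$, the set of pairs $(v,v')$ with $R_t(v,\bar v,v',\bar v')=0$ is invariant under parallel transport at each $t>0$. This local statement is Mok's null vector computation \cite{Mok} combined with the strong maximum principle of Brendle and Schoen \cite{BS}; see \cite{Gu} and \cite[Appendix]{Wi}. If a pair of nonzero vectors lay in this set, averaging over $U(n)$ would give $S_t\equiv0$. This is false for small $t$. \qed

\subsection{Proof of Theorem \ref{thm:YY}}
All terms in the binomial expansion are nonnegative, so it suffices to prove that
\begin{equation}\label{eq:goal}
\sup_{R>0}\int_{B(o,R)}(\Ric+R^{-2}\om)^n<\infty.
\end{equation}
The integral does not decrease on passing to the universal cover. For a product, it is bounded by a constant times the product of the corresponding integrals of the factors. It is clearly bounded for flat factors and for compact factors. By the de Rham decomposition, we may therefore assume that $X$ is as in Theorem \ref{thm:flow}. Only large $R$ need be considered.

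Choose $t_1>0$ with $\lambda(o,t_1)>0$, and let $R^2\ge2t_1$. Since $d_{t_1}\le d$, inequality \eqref{eq:harnack} gives
$$\Ric_t\ge\frac ct\,\om_t\quad\text{on }B(o,R)\times[R^2,2R^2],\qquad c=e^{-2}t_1\lambda(o,t_1).$$
Integrating the flow equation, we get $\om_{2R^2}\le2^{-c}\om$ on $B(o,R)$. On this ball, therefore,
$$\Ric+\frac{\om}{R^2}\le\frac2{1-2^{-c}}\Big(\Ric+\frac{\om-\om_{2R^2}}{2R^2}\Big).$$
Now \eqref{eq:goal} follows from Theorem \ref{thm:flow}(2). \qed

\subsection{Proof of Theorem \ref{thm:unif}}
Consider the de Rham factors of the universal cover $\tilde X$. The flat factor is a complex Euclidean space. The compact factors are biholomorphic to Hermitian symmetric spaces by \cite{Mok}. Every other factor carries a complete K\"ahler metric with $BK>0$ by Theorem \ref{thm:flow}(3). It is thus biholomorphic to a complex Euclidean space by \cite[Theorem 1.1]{O}. Hence $\tilde X\cong\CC^m\times M$.

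Suppose that $\Ric>0$ at one point. As in \cite{DPS4}, the finiteness of $\int_{\tilde X}\Ric^n$ forces $\pi_1(X)$ to be finite. A deck transformation of prime order would descend to $\CC^m$, where it has a fixed point by Smith theory. It would then have a fixed point in the fibre $M$ over that point, by the holomorphic Lefschetz formula. This is impossible, so $X=\tilde X$.

Finally, if $BK>0$ at one point, then $X$ is also irreducible. If in addition $X$ is noncompact, then $X\cong\CC^n$. \qed

\begin{thebibliography}{99}

\bibitem{BS} S. Brendle and R. Schoen: \emph{Classification of manifolds with weakly $1/4$-pinched curvatures}, Acta Math. \textbf{200} (2008), 1--13.

\bibitem{BM} H. Brezis and F. Merle: \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations \textbf{16} (1991), 1223--1253.

\bibitem{Cao} H.-D. Cao: \emph{On Harnack's inequalities for the K\"ahler--Ricci flow}, Invent. Math. \textbf{109} (1992), 247--263.

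\bibitem{CZ} B.-L. Chen and X.-P. Zhu: \emph{Positively curved complete noncompact K\"ahler manifolds}, Acta Math. Sci. \textbf{29B} (2009), 829--845.

\bibitem{DPS1} V. Datar, V. P. Pingali and H. Seshadri: \emph{The complex Monge--Amp\`ere equation and an application to uniformisation of surfaces}, arXiv preprint, November 2025.

\bibitem{DPS2} V. Datar, V. P. Pingali and H. Seshadri: \emph{Uniformisation of complete K\"ahler surfaces with positive sectional curvature}, arXiv:2604.11220.

\bibitem{DPS3} V. Datar, V. P. Pingali and H. Seshadri: \emph{The top Yau--Yang conjecture for K\"ahler manifolds with positive sectional curvature}, arXiv:2606.19806.

\bibitem{DPS4} V. Datar, V. P. Pingali and H. Seshadri: \emph{Positive bisectional curvature, Ricci mass, and the fundamental group}, arXiv:2610.09989.

\bibitem{Dem} J.-P. Demailly: \emph{Complex analytic and differential geometry}, online book.

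\bibitem{GK} I. Gohberg and M. G. Krein: \emph{Systems of integral equations on a half line with kernels depending on the difference of arguments}, Amer. Math. Soc. Transl. (2) \textbf{14} (1960), 217--287.

\bibitem{Gu} H.-L. Gu: \emph{A new proof of Mok's generalized Frankel conjecture theorem}, Proc. Amer. Math. Soc. \textbf{137} (2009), 1063--1068.

\bibitem{Ham} R. S. Hamilton: \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986), 153--179.

\bibitem{JL} W. Jiang and G. Liu: \emph{An $L^1$ bound for Ricci curvature on K\"ahler manifolds}, arXiv:2610.28142.

\bibitem{LT} M.-C. Lee and L.-F. Tam: \emph{Chern--Ricci flows on noncompact complex manifolds}, J. Differential Geom. \textbf{115} (2020), 529--564.

\bibitem{LS} P. Li and R. Schoen: \emph{$L^p$ and mean value properties of subharmonic functions on Riemannian manifolds}, Acta Math. \textbf{153} (1984), 279--301.

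\bibitem{LW} P. Li and J. Wang: \emph{Comparison theorem for K\"ahler manifolds and positivity of spectrum}, J. Differential Geom. \textbf{69} (2005), 43--74.

\bibitem{LY} P. Li and S.-T. Yau: \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

\bibitem{L1} G. Liu: \emph{On Yau's uniformization conjecture}, Camb. J. Math. \textbf{7} (2019), 33--70.

\bibitem{L2} G. Liu: \emph{Three circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds}, Duke Math. J. \textbf{165} (2016), 2899--2919.

\bibitem{L3} G. Liu: \emph{Cohn-Vossen inequality on certain noncompact K\"ahler manifolds}, Math. Z. (2022).

\bibitem{LZ} G. Liu and B. Zhu: \emph{Noncompactifiable K\"ahler threefolds with positive Ricci curvature}, arXiv:2611.25716.

\bibitem{Mok} N. Mok: \emph{The uniformization theorem for compact K\"ahler manifolds of nonnegative holomorphic bisectional curvature}, J. Differential Geom. \textbf{27} (1988), 179--214.

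\bibitem{NT} L. Ni and L.-F. Tam: \emph{Plurisubharmonic functions and the structure of complete K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. \textbf{64} (2003), 457--524; numbering as in arXiv:math/0304096.

\bibitem{O} OpenAI: \emph{Uniformization of complete K\"ahler manifolds with positive bisectional curvature}, preprint, 23 September 2026, \url{https://github.com/openai/math}.

\bibitem{Pet} A. M. Petrunin: \emph{An upper bound for the curvature integral}, St. Petersburg Math. J. \textbf{20} (2009), 255--265.

\bibitem{SW} M. Sherman and B. Weinkove: \emph{Interior derivative estimates for the K\"ahler--Ricci flow}, Pacific J. Math. \textbf{257} (2012), 491--501.

\bibitem{ST} M. Simon and P. M. Topping: \emph{Local control on the geometry in 3D Ricci flow}, J. Differential Geom. \textbf{122} (2022), 467--518.

\bibitem{Tian} G. Tian: \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. \textbf{32} (1990), 99--130.

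\bibitem{Wi} B. Wilking: \emph{A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities}, J. Reine Angew. Math. \textbf{679} (2013), 223--247.

\bibitem{Yang} B. Yang: \emph{On a problem of Yau regarding a higher dimensional generalization of the Cohn--Vossen inequality}, Math. Ann. \textbf{355} (2013), 765--781.

\bibitem{Yau} S.-T. Yau: \emph{Open problems in geometry}, in Chern -- a great geometer of the twentieth century, International Press, Hong Kong, 1992, 275--319.

\end{thebibliography}
\end{document}
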